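\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nz}[1]{[\![#1]\!]}

\title{Sharp Adams inequalities with several dilation parameters\\ and applications to non-elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the sharp Adams inequality for potentials whose kernels are homogeneous under an $m$-parameter group of diagonal dilations of $\R^n$ or of a nilpotent group. No smoothness is required of the kernel. The critical growth is $\exp(\gamma|u|^{p'/m})$, the best $\gamma$ is determined by a maximal section of a simplex, and for $m\ge2$ the endpoint inequality holds with an additional unbounded factor. We deduce the best Moser--Trudinger constant of every left-invariant differential operator that is critical for such a group, with no ellipticity assumption. Inequalities with exact growth conditions follow for operators governed by a Newton polyhedron and for tensor products. We also extend the Chang--Marshall theorem to the polydisc.
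\end{abstract}

\section{Introduction}

Let $D$ be a differential operator, $1<p<\infty$, and $\beta=p/(p-1)$. We study two families of inequalities, indexed by an integer $m\ge1$, for functions with $\|Du\|_p\le1$:
\begin{align}
\int_\Omega (1+|u|)^{\beta(1-\frac1m)}\exp\big[\gamma|u|^{\beta/m}\big]dx&\le C|\Omega|, && u\in C_c^\infty(\Omega),\label{I1}\\
\int_{\{|u|\ge1\}} |u|^{\beta(1-\frac1m-\frac qp)}\exp\big[\gamma|u|^{\beta/m}\big]dx&\le C\|u\|_q^q, && u\in C_c^\infty(\R^n).\label{I2}
\end{align}
In \eqref{I1}, $\Omega$ is any open set of finite measure and $C$ does not depend on it.

The \emph{classical Moser--Trudinger inequality} is \eqref{I1} with $m=1$. The best $\gamma$ was found by Moser [Mo] for the gradient and by Adams [A] for $\nabla^\alpha$ with $p=n/\alpha$. Adams' method was carried to the Heisenberg group in [CL], to Carnot groups in [BMT], and to measure spaces and general elliptic operators in [FM1].

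The \emph{inequality with exact growth condition} is \eqref{I2} with $m=1$. For $q=p$ it originates in [IMN] and was extended in [LTZ], [MS], [Q]. Morpurgo and Qin [MQ] proved it for all $q\ge1$ and for Riesz-like potentials on metric measure spaces. It implies the \emph{Ruf inequality} [Ruf], [FM2], in which the constraint is $\|u\|_p^p+\|Du\|_p^p\le1$.

All of these results concern a single scale parameter. The kernel that inverts $D$ lies in weak $L^\beta$, and the proofs reduce to a problem in one variable. Many operators with a critical Sobolev embedding have a larger group of symmetries. Examples are the mixed gradient $\nabla_x\nabla_y$, the pair $(\partial_x\partial_y,\partial_z)$, and the product $XY$ of the horizontal fields on the Heisenberg group. These operators are not hypoelliptic, and the level sets of their kernels have infinite measure, so the theory above does not apply.

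Singular integrals for multi-parameter dilation groups were studied in [RS] and [FP], and fractional integrals for Zygmund dilations in [W]. The work closest to ours is that of Krbec and Schmeisser [KS], who found exponential target spaces for functions of dominating mixed smoothness. For tensor products on a product of bounded sets, one can also get subcritical inequalities by tensorizing one-parameter moment bounds. We know of no earlier result giving the best constant in \eqref{I1} or \eqref{I2}, or the endpoint inequality, for any $m\ge2$.

We obtain these for every $m$. If $\|Du\|_p$ is invariant under an $m$-parameter group of diagonal dilations containing a contraction, then \eqref{I1} holds for a given $\gamma>0$ \emph{if and only if}
\[
\gamma\le\big(A(D)\,v\big)^{-1/m}.
\]
Here $A(D)$ is the least $L^\beta$ mass, modulo dilations, of a homogeneous fundamental solution, and $v$ is the largest volume of a section of a simplex parallel to the Lie algebra of the dilation group. Under a regularity condition, which we verify for large classes of operators, \eqref{I2} holds with the same constant. For instance,
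\begin{equation}\label{I3}
\int_\Omega(1+|u|)\,e^{\gamma|u|}dx\le C|\Omega|
\end{equation}
holds with the following best constants:
\[
\begin{array}{lll}
\|\nabla_x\nabla_yu\|_2\le1 &\text{on }\R^2\times\R^2, &\gamma=4\sqrt2\,\pi;\\[2pt]
\|u_{xy}\|_2^2+\|u_z\|_2^2\le1 &\text{on }\R^3, &\gamma=2\sqrt3\,\pi;\\[2pt]
\|XYu\|_2\le1 &\text{on }\mathbb H^1, &\gamma=\sqrt6\,\pi.
\end{array}
\]
Two features do not occur when $m=1$. The endpoint inequality carries an unbounded factor. Also, the critical constant on a fixed bounded set can be larger than the universal one: in the first example it is $8\pi$.

The paper is organized as follows. Section 2 states the inequalities (Theorems 1 and 2) and their sharpness (Theorem 3). Theorems 1 and 2 are proved in Sections 3 and 4. We follow Adams' two steps, a rearrangement inequality and then an exponential lemma. The first step is O'Neil's inequality [ON], applied one variable at a time with iterated rearrangements as in [B]. The second step is Proposition 1, which replaces the Adams--Garsia lemma and is proved in Section 5. Its point is that one function can be nearly extremal only for a bounded cluster of shapes of boxes. Theorem 3 is proved in Section 6. Sections 7, 8 and 9 treat constant coefficient operators, product spaces, and the operator $XY$. Three lemmas are proved in the Appendices.

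\section{Adams inequalities with several dilation parameters}

We give $\R^n$ a group law with identity $0$, of the form
\[
(xy)_i=x_i+y_i+\pi_i(x_1,\dots,x_{i-1},y_1,\dots,y_{i-1}),
\]
where the $\pi_i$ are polynomials. This covers ordinary addition, Carnot groups, and their products. For $b,g\in\R^n$ let
\[
\tr b=b_1+\dots+b_n,\qquad \delta_gx=(e^{g_1}x_1,\dots,e^{g_n}x_n).
\]
Inequalities between vectors, and the minimum $a\wedge a'$, are taken coordinatewise.

Fix an $m$-dimensional subspace $\g\subset\R^n$, with a Lebesgue measure $dg$, such that
\begin{itemize}
\item[i)] $\delta_g$ is a group automorphism for every $g\in\g$;
\item[ii)] $\g$ contains a vector $g_*$ with positive entries. We normalize $\tr g_*=1$.
\end{itemize}
Define
\begin{equation}\label{v}
v=\max_{\tr a=1}\big|\{g\in\g: g\le a,\ \tr g\ge0\}\big|,\qquad
v_0=\max_{\tr a=1}\big|\{g\in\g: 0\le g\le a\}\big|,
\end{equation}
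where $a$ ranges over $\R^n$. Thus $v$ is the largest volume of a section of the standard $n$-simplex parallel to $\g$.

We use logarithmic coordinates $x_i=\varsigma_ie^{-b_i}$, with $\varsigma\in\{\pm1\}^n$ and $b\in\R^n$. The map
\[
f\mapsto\tilde f_r(\varsigma,b)=e^{-\tr b/r}f(x)
\]
preserves $L^r$ norms. We call $f$ \emph{$r$-homogeneous} if $f\circ\delta_g=e^{-\tr g/r}f$ for all $g\in\g$. This means that $\tilde f_r$ is invariant under translation by $\g$, and we then put
\[
[f]_r^r=\sum_\varsigma\int_{\R^n/\g}|\tilde f_r|^r,
\]
using the quotient of $db$ by $dg$. A \emph{Riesz-like kernel} is a measurable, $\beta$-homogeneous function $K:\R^n\to\R^N$ whose \emph{mass} $A=[K]_\beta^\beta$ is positive and finite. Its potential is
\[
T_Kf(x)=\int K(y)\cdot f(xy)\,dy .
\]
The product $Av$ does not depend on the normalization of $dg$. For the usual dilations of $\R^n$ it equals $\frac1n\int_{S^{n-1}}|K|^\beta$.

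\begin{theorem}\label{T1}
Let $K$ be a Riesz-like kernel of mass $A$, and let
\begin{equation}\label{gam}
\gamma=(Av)^{-1/m},\qquad \gamma_0=(Av_0)^{-1/m}.
\end{equation}
There is $C$ such that, for every set $\Omega$ of finite measure and every $f$ vanishing outside $\Omega$ with $\|f\|_p\le1$, the function $u=T_Kf$ satisfies
\begin{equation}\label{main}
\int_\Omega(1+|u|)^{\beta(1-\frac1m)}\exp\big[\gamma|u|^{\beta/m}\big]dx\le C|\Omega|.
\end{equation}
If $\Omega$ is bounded and $\gamma'<\gamma_0$, then also
\begin{equation}\label{bdd}
\int_\Omega\exp\big[\gamma'|u|^{\beta/m}\big]dx\le C(\Omega,\gamma').
\end{equation}
\end{theorem}

Let $D$ be a left-invariant differential operator from real functions to $\R^N$-valued functions. We call $D$ \emph{critical} if
\[
D(u\circ\delta_g)=e^{\tr g/p}(Du)\circ\delta_g,\qquad g\in\g .
\]
A \emph{fundamental kernel} of $D$ is a Riesz-like kernel $K$ with $u(0)=\int K\cdot Du$ for all $u\in C_c^\infty$. By left invariance, $u=T_K(Du)$. Let $A(D)$ be the infimum of the masses of the fundamental kernels, with $A(D)=\infty$ if there are none. A fundamental kernel of mass $A(D)$ is called \emph{minimal}.

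The exact growth condition requires one more notion. Let $\g_0=\{g\in\g:\tr g=0\}$. For a function $W$ invariant under all $\delta_g$ with $g\in\g_0$, put
\[
\nz W_r^r=\sum_\varsigma\int_{\R^n/\g_0}|\tilde W_r|^r.
\]
A function is \emph{$r$-localized} if it is dominated by such a $W$ with $\nz W_{r-\eta}+\nz W_{r+\eta}<\infty$ for some $\eta>0$. For a Riesz-like kernel let $K_>=K\chi_{\{|K|>1\}}$ and $K_<=K-K_>$. The measure $|K|^\beta dx$ is dilation invariant, and $|K|^{r-\beta}$ is an exponential function along each orbit $\tau\mapsto\delta_{\tau g_*}x$. Hence
\begin{equation}\label{split}
\nz{K_>}_r<\infty\quad(0<r<\beta),\qquad \nz{K_<}_r<\infty\quad(r>\beta).
\end{equation}
We call $D$ \emph{regular} if it has a minimal kernel $K$ and, for each $1<q<\infty$, there are a $\beta$-localized $E$ and a $q'$-localized $\rho$ such that
\begin{equation}\label{reg}
u(0)=\int(K_>+E)\cdot Du+\int\rho\,u,\qquad u\in C_c^\infty .
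\end{equation}

\begin{theorem}\label{T2}
Let $D$ be critical, and let $Sf=\int_\g e^{\tr g/p}f\circ\delta_g\,dg$.

(a) We have
\begin{equation}\label{dual}
A(D)^{-1/\beta}=\inf\big\{[SD\varphi]_p:\ \varphi\in C_c^\infty,\ \varphi(0)=1\big\}.
\end{equation}
If $A(D)<\infty$ there is a unique minimal kernel, and \eqref{main}, \eqref{bdd} hold with $A=A(D)$ for all $u\in C_c^\infty(\Omega)$ with $\|Du\|_p\le1$.

(b) Let $D$ be regular and $\gamma=(A(D)v)^{-1/m}$. Then \eqref{I2} holds for every $1<q<\infty$. Moreover, for $u\in C_c^\infty$ with $\|u\|_p^p+\|Du\|_p^p\le1$,
\begin{equation}\label{ruf}
\int_{\{|u|\ge1\}}\exp\big[\gamma|u|^{\beta/m}\big]dx\le C.
\end{equation}
\end{theorem}

\begin{theorem}\label{T3}
(a) In Theorems \ref{T1} and \ref{T2}, the constant $\gamma$ in \eqref{main}, \eqref{I2} and \eqref{ruf} cannot be increased. If $\gamma'>\gamma_0$, then \eqref{bdd} fails on every nonempty bounded open set. If $A(D)=\infty$, then \eqref{I1} fails for every $\gamma>0$.

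(b) If $A(D)<\infty$ and the infimum in \eqref{dual} is attained, then the powers in front of the exponential in \eqref{I1} and \eqref{I2} cannot be increased when $\gamma=(A(D)v)^{-1/m}$.
\end{theorem}

\begin{rk}
The number $A(D)$ is explicit for constant coefficients and $p=2$ (Theorem \ref{T4}), and for tensor products of the classical operators (Theorem \ref{T5}). In general it is the value of a convex minimization problem. We do not treat $q=1$ in \eqref{I2}.
\end{rk}

\section{Proof of Theorem \ref{T1}}

For $f$ on $\R^n$, let $f^\sharp$ be the function on $(0,\infty)^n$ obtained by taking the decreasing rearrangement of $|f|$ in $x_n$, then in $x_{n-1}$, and so on. It is equimeasurable with $|f|$ and nonincreasing in each variable. The operation is monotone, and it commutes with diagonal dilations and with the truncations $f\mapsto f\chi_{\{|f|>c\}}$.

Points of $(0,\infty)^n$ are written $t=(e^{-b_1},\dots,e^{-b_n})$. For $a\in\R^n$ let
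\[
R_a=\{t: t_i>e^{-a_i}\text{ for all } i\}=\{b<a\},\qquad\text{so that}\quad R_a\cap R_{a'}=R_{a\wedge a'} .
\]
Let $M_a$ be the product of the $n$ commuting operators whose $i$-th member replaces a function of $t_i$, on the interval $(0,e^{-a_i}]$, by its average over that interval. In particular $M_aH=H$ on $R_a$. For a function $U\ge0$ on $\R^n$ we write $u\prec U$ if
\begin{equation}\label{prec}
\int(|u|-\lambda)_+dx\le\int_{\R^n}(U(a)-\lambda)_+\,e^{-\tr a}da\qquad\text{for all }\lambda>0.
\end{equation}

A \emph{model kernel} is a function $k\ge0$ on $(0,\infty)^n$, nonincreasing in each variable, of the form
\[
k(t)^\beta=\omega(b)e^{\tr b},
\]
where $\omega$ is $\g$-invariant and the mass $\int_{\R^n/\g}\omega$ is finite. Thus $k^\beta dt=\omega\,db$. By monotonicity,
\begin{equation}\label{om}
\omega(b)\le e^n\int_{b+[0,1]^n}\omega\le C .
\end{equation}
For $h\in\R$ and a fixed $\epsilon\in(0,1)$ put
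\[
\Theta_h(k)=\min\{k^\beta e^{-h},\,k^{-\beta}e^{h}\}^\epsilon .
\]
The next two lemmas are proved in Appendices A and B.

\begin{lemma}\label{L1}
(a) If $|u|\le\sum_jT_{|K_j|}|f_j|$, a finite sum with arbitrary measurable $K_j,f_j$, then $u\prec U$ with $U(a)=\sum_j\int M_aK_j^\sharp\; f_j^\sharp\,dt$. If $u$ vanishes outside a cube of side $1$, the right side of \eqref{prec} may be restricted to $a\ge0$.

(b) If $K$ is Riesz-like, then $K^\sharp$ is a model kernel with the same mass.

(c) If $W$ is $r$-localized, then $(W^\sharp)^r\le k_0^\beta\,\Theta_0(k_0)$ for some model kernel $k_0$ and some $\epsilon$. This remains true if $k_0$ is enlarged or $\epsilon$ is decreased.
\end{lemma}

\begin{lemma}\label{L2}
Let $k$ be a model kernel of mass $A$, let $1<r<\infty$, and let $L\ge\max\{1,\tr a-h\}$. With $C$ independent of $a,h,L$,
\begin{align}
\int_{R_a\cap\{k^\beta>e^h\}}k^\beta dt&\le Av(\tr a-h)_+^m+CL^{m-1},\label{e1}\\
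\int_{R_a}k^\beta\Theta_h(k)\,dt&\le CL^{m-1},\label{e2}\\
\int_{R_a^c}(M_aH)^rdt&\le CL^{m-1}\quad\text{if } H\ge0,\ H^r\le k^\beta\min\{1,k^\beta e^{-h}\}^\epsilon.\label{e3}
\end{align}
Also, if $0<\sigma<1/r'$ and $F\ge0$, there is a function $\Phi$ on $\R^n$ with
\begin{equation}\label{e4}
\int M_a\big(e^{(\frac1r+\sigma)\tr b}\big)F\,dt\le e^{\sigma\tr a}\Phi(a),\qquad \|\Phi\|_s\le C\|F\|_{r'}\quad(s\ge r').
\end{equation}
\end{lemma}

The key step is the following proposition, whose proof is given in Section \ref{SP}.

\begin{prop}\label{P}
Let $\theta\in\R$ and $h_\ell=\theta\log\ell$, and let $F\ge0$ satisfy $\|F\|_p\le1$. Suppose that $u\prec U_\ell$ for each integer $\ell\ge2$, and that the following hold.

\smallskip
\noindent{\rm(G1)} For every sufficiently small $\eta>0$,
\[
\int_{\{U_\ell>\ell^{m/\beta}\}}e^{-\eta\tr a}da\le C_\eta\ell^{C_\eta}.
\]
{\rm(G2)} For all $\ell$ and $a$ there is a function $\kappa\ge0$ such that, with $L=\max\{\ell,\tr a-h_\ell\}$,
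\begin{gather*}
U_\ell(a)\le\int\kappa F\,dt+B\ell^{\frac m\beta-1}(L/\ell)^m,\qquad \int_{R_a^c}\kappa^\beta dt\le BL^{m-1},\\
\int_{R_{a'}}\kappa^\beta dt\le(\tr a'-h_\ell)_+^m+BL^{m-1}\quad\text{for all }a'\le a.
\end{gather*}
Then there are $u_0$ and $C$, depending only on $n,m,p,\theta,B$ and the constants in {\rm(G1)}, such that
\[
\int_{\{|u|>u_0\}}|u|^{\theta\beta/m}\exp\big[|u|^{\beta/m}\big]dx\le C .
\]
\end{prop}

\noindent{\bf Proof of \eqref{main}.}
The substitution $f\mapsto e^{\tr g/p}f\circ\delta_g$ preserves $\|f\|_p$ and replaces $u$ by $u\circ\delta_g$, so we may assume $|\Omega|=1$. Multiplying $K$ by a constant, we may assume $Av=1$. Let
\[
k=K^\sharp,\qquad F=f^\sharp,\qquad U(a)=\int M_ak\;F\,dt .
\]
Then $u\prec U$, $|\{F>0\}|\le1$ and $\|F\|_1\le1$. We apply Proposition \ref{P} with $U_\ell=U$ and $\theta=m-1$.

By \eqref{om}, $k\le1+k^{1+\sigma\beta}\le1+Ce^{(1/\beta+\sigma)\tr b}$. So \eqref{e4} gives $U\le1+Ce^{\sigma\tr a}\Phi$ with $\|\Phi\|_p\le C$. Where $U>2^{m/\beta}$ we get $e^{-p\sigma\tr a}\le C\Phi^p$, and (G1) follows.

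For (G2) let $\kappa=\chi_{\{F>0\}}M_ak$ and $h=h_\ell$. Note that $e^h=\ell^{m-1}\le L^{m-1}$. We have
\[
\kappa^\beta\le k^\beta\chi_{\{k^\beta>e^h\}}+e^h\chi_{\{F>0\}}\ \text{ on }R_a,\qquad
\kappa\le M_a\big(k\chi_{\{k^\beta>e^h\}}\big)+e^{h/\beta}\chi_{\{F>0\}}\ \text{ on }R_a^c .
\]
Now (G2) follows from \eqref{e1} and \eqref{e3}. The set $\Omega\cap\{|u|\le u_0\}$ contributes at most a constant, which proves \eqref{main}. The same argument for $T_{|K|}|f|$ shows that the integral defining $u$ converges absolutely almost everywhere.

\medskip
\noindent{\bf Proof of \eqref{bdd}.}
After a dilation, $\Omega$ lies in a cube of side $1$, so $F$ vanishes outside $(0,1]^n$. Let $a\ge0$ and $L=\max\{1,\tr a\}$. H\"older's inequality and \eqref{e3} with $h=0$ give
\[
U(a)^\beta\le\int_{0\le b\le a}\omega\,db+CL^{m-1}.
\]
By ii), each coset of $\g$ has a representative $c\le0$. Its intersection with $\{0\le b\le a\}$ is contained in $c+\{g\in\g:0\le g\le a-c\}$, so it has volume at most $v_0(L-\tr c)^m$. That volume is also at most $vL^m$. By dominated convergence on $\R^n/\g$,
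\[
U(a)^\beta\le(Av_0+o(1))L^m\qquad\text{as }L\to\infty .
\]
Hence $\int_{a\ge0}\exp[\gamma'U^{\beta/m}-\tr a]\,da\le C$ for $0<\gamma'<\gamma_0$. Up to a bounded error, $\exp[\gamma's^{\beta/m}]$ is comparable to a convex function vanishing near $0$. Such a function is a positive superposition of the functions $(s-\lambda)_+$. Thus \eqref{bdd} follows from Lemma \ref{L1}(a) applied to $u\chi_\Omega$. \qed

\section{Proof of Theorem \ref{T2}}

\noindent{\bf Proof of (a).}
If $f$ is a Schwartz function, then $|\tilde f_p|\le Ce^{-c|b|}$. In logarithmic coordinates $S$ is integration over the cosets of $\g$. Hence $Sf$ is $p$-homogeneous with $[Sf]_p<\infty$, and for every Riesz-like $K$
\begin{equation}\label{unf}
\int K\cdot f\,dx=\sum_\varsigma\int_{\R^n/\g}\tilde K_\beta\cdot\widetilde{(Sf)}_p ,
\end{equation}
with absolute convergence. So $K$ is a fundamental kernel exactly when it represents a bounded extension, to $L^p$ of the quotient, of the functional $SD\varphi\mapsto\varphi(0)$. The Hahn--Banach theorem gives \eqref{dual} and the existence of a minimal kernel. Uniqueness follows from the strict convexity of $L^\beta$. Finally, apply Theorem \ref{T1} to $f=Du$.

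\medskip
\noindent{\bf Proof of \eqref{I2}.}
We may assume $A(D)v=1$ and, after a dilation, $\|u\|_q=1$. Let
\[
\theta=m-1-\frac{mq}p,\qquad\text{so that}\qquad \frac\theta q+\frac{m-1}{q'}=\frac m\beta-1 .
\]
Fix $\ell$, and let $h=h_\ell$ and $g=hg_*$. Applying \eqref{reg} to $y\mapsto u(x\,\delta_{-g}y)$ gives
\[
u=T_{K\chi_{\{|K|^\beta>e^h\}}}Du+T_{E_h}Du+T_{\rho_h}u,\qquad E_h=e^{h/\beta}E\circ\delta_g,\quad\rho_h=e^h\rho\circ\delta_g .
\]
Let $k=K^\sharp$ and $F=(Du)^\sharp$. By Lemma \ref{L1}(c) and homogeneity, there is a model kernel $k_0\ge k$, independent of $\ell$, such that
\[
E_h^\sharp\le k_0\Theta_h(k_0)^{1/\beta},\qquad \rho_h^\sharp\le V:=e^{h/q}\big(k_0^\beta\Theta_h(k_0)\big)^{1/q'} .
\]
Put $H=k\chi_{\{k^\beta>e^h\}}+k_0\Theta_h(k_0)^{1/\beta}$. By Lemma \ref{L1}(a),
\[
u\prec U_\ell,\qquad U_\ell(a)=\int M_aH\;F\,dt+\int M_aV\;u^\sharp\,dt .
\]

We check (G2) with $\kappa=M_aH$. Since $H\le2k_0$,
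\[
H^\beta\le k^\beta\chi_{\{k^\beta>e^h\}}+Ck_0^\beta\Theta_h(k_0)^{1/\beta}.
\]
So \eqref{e1} and \eqref{e2}, the latter with $\epsilon/\beta$ in place of $\epsilon$, give the bound on $R_{a'}$. The bound on $R_a^c$ is \eqref{e3}, applied to each term of $H$. Next, \eqref{e2} and \eqref{e3} with $r=q'$ give
\[
\int M_aV\;u^\sharp\,dt\le\|M_aV\|_{q'}\le C\ell^{\theta/q}L^{(m-1)/q'}\le C\ell^{\frac m\beta-1}(L/\ell)^m .
\]

For (G1), note that for small $\sigma>0$
\[
H\le C\ell^Ce^{(1/\beta+\sigma)\tr b},\qquad V\le C\ell^Ce^{(1/q'+\sigma)\tr b}.
\]
By \eqref{e4}, $U_\ell\le\ell^Ce^{\sigma\tr a}\Phi$ with $\|\Phi\|_s\le C$, where $s=\max\{p,q\}$. This gives (G1) with $\eta=s\sigma$.

Proposition \ref{P} now bounds the integral over $\{|u|>u_0\}$. The remaining part is bounded by Chebyshev's inequality.

\medskip
\noindent{\bf Proof of \eqref{ruf}.}
Let $u\ne0$, $\tau=\min\{\|u\|_p^p,\frac12\}$ and $w=(1-\tau)^{-1/p}u$. Then $\|Dw\|_p\le1$, $\|w\|_p^p\le4\tau$, and $|u|^{\beta/m}\le(1-c\tau)|w|^{\beta/m}$. Therefore
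\[
\exp\big[\gamma|u|^{\beta/m}\big]\le\frac{C\exp\big[\gamma|w|^{\beta/m}\big]}{\tau|w|^{\beta/m}} .
\]
Apply \eqref{I2} to $w$ with $q=p$. \qed

\section{Proof of Proposition \ref{P}}\label{SP}

Fix a large $\ell_0\ge2|\theta|$. Let
\[
\E=\{(\ell,a):\ell\ge\ell_0,\ U_\ell(a)>\ell^{m/\beta}\},\qquad d=d(\ell,a)=\tr a-h_\ell-\ell ,
\]
so that $L=\ell+d_+$. We give $\E$ the product of counting measure and Lebesgue measure. By (G2) and H\"older's inequality,
\[
U_\ell(a)\le\big((\ell+d)_+^m+2BL^{m-1}\big)^{1/\beta}+B\ell^{\frac m\beta-1}(L/\ell)^m .
\]
If $(\ell,a)\in\E$ and $d\le0$, this forces $(1+d/\ell)_+^m\ge1-C/\ell$. So, for $\ell_0$ large, we have on $\E$
\begin{equation}\label{d}
d\ge-C,\qquad U_\ell(a)-\ell^{m/\beta}\le C\ell^{\frac m\beta-1}(1+|d|)^m .
\end{equation}
Use \eqref{prec} with $\lambda=\ell^{m/\beta}$, and recall that $\ell^\theta=e^{h_\ell}$. We get
\[
\ell^\theta e^\ell\,\big|\{|u|>(\ell+1)^{m/\beta}\}\big|\le C\int_{\{a:(\ell,a)\in\E\}}(1+|d|)^me^{-d}\,da .
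\]
The integral to be estimated, with $u_0=(\ell_0+1)^{m/\beta}$, is at most a constant times the sum of the left sides over $\ell\ge\ell_0$. It is therefore enough to prove that
\begin{equation}\label{goal}
|\E_\lambda|\le Ce^{\lambda/2}\quad(\lambda\ge1),\qquad\text{where }\E_\lambda=\E\cap\{d\le\lambda\}.
\end{equation}
We split $\E_\lambda$ at $\ell=N_0\lambda$, with $N_0\ge1$ chosen below.

\medskip
\noindent\emph{The part $\ell>N_0\lambda$.}
We show that this part has diameter at most $C\lambda$. Until $N_0$ is chosen, constants do not depend on it.

Let $(\ell,a)$ belong to this part and put $\bar\kappa=\ell^{-m/\beta}\kappa$. Since $L\le\ell+\lambda\le2\ell$, condition (G2) gives
\begin{equation}\label{near}
\int\bar\kappa F\ge1-\frac C\ell,\qquad 1-\frac C\ell\le\int\bar\kappa^\beta\le1+\frac{C\lambda}\ell,\qquad\int_{R_a^c}\bar\kappa^\beta\le\frac C\ell .
\end{equation}
The lower bound in the middle follows from the first estimate by H\"older's inequality. Hence the defect in Young's inequality,
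\[
Y=\frac{\bar\kappa^\beta}\beta+\frac{F^p}p-\bar\kappa F\ge0,
\]
satisfies $\int Y\le C\lambda/\ell$. Pointwise, $F^p\le C(Y+\bar\kappa^\beta)$ and $\bar\kappa^\beta\le C(Y+F^p)$. Thus, for every measurable set $\Sigma$,
\begin{equation}\label{comp}
\int_\Sigma F^p\le C\Big(\frac\lambda\ell+\int_\Sigma\bar\kappa^\beta\Big),\qquad
\int_\Sigma\bar\kappa^\beta\le C\Big(\frac\lambda\ell+\int_\Sigma F^p\Big).
\end{equation}
In particular $\int_{R_a^c}F^p\le C\lambda/\ell$.

Let $(\ell',a')$ be a second point of this part, with $\ell'\le\ell$. The same bound holds for it, with the same $F$. Since $R_{a\wedge a'}=R_a\cap R_{a'}$, the integral of $F^p$ outside $R_{a\wedge a'}$ is at most $C\lambda/\ell'$. By \eqref{near}, \eqref{comp} and (G2),
\[
1-\frac{C\lambda}{\ell'}\le\int_{R_{a\wedge a'}}\bar\kappa^\beta\le\ell^{-m}\big(\tr(a\wedge a')-h_\ell\big)_+^m+\frac C\ell .
\]
Now $\lambda/\ell'<1/N_0$. If $N_0$ is large we obtain
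\begin{equation}\label{meet}
\ell+h_\ell-\frac{C\lambda\ell}{\ell'}\le\tr(a\wedge a')\le\tr a'\le\ell'+h_{\ell'}+\lambda .
\end{equation}
Since $\ell'\ge2|\theta|$, we have $|h_\ell-h_{\ell'}|\le(\ell-\ell')/2$. So \eqref{meet} gives
\[
\ell-\ell'\le C\lambda\ell/\ell'\le C\ell/N_0 .
\]
Fix $N_0$ so large that this implies $\ell\le2\ell'$. Then $\ell-\ell'\le C\lambda$. Both $\tr a$ and $\tr a'$ are at most $\ell+h_\ell+\lambda$, so by \eqref{meet}
\[
\sum_i|a_i-a_i'|=\tr a+\tr a'-2\tr(a\wedge a')\le C\lambda .
\]
This part of $\E_\lambda$ therefore has measure at most $C\lambda^{n+1}$.

\medskip
\noindent\emph{The part $\ell\le N_0\lambda$.}
Here $\tr a\le\ell+h_\ell+\lambda\le C_1\lambda$. Use (G1) with a fixed $\eta\le1/(4C_1)$. The measure of this part is at most
\[
e^{\lambda/4}\sum_{\ell\le N_0\lambda}C_\eta\ell^{C_\eta}\le Ce^{\lambda/2}.
\]
This proves \eqref{goal}. \qed

\section{Proof of Theorem \ref{T3}}

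Let $\Pi\subset\g$ be a convex body and $f$ a Schwartz function. For $L\ge1$ put
\[
f_L=\int_{L\Pi}e^{\tr g/p}f\circ\delta_g\,dg .
\]
Write $b=g'+c$ with $g'\in\g$ and $c\perp\g$. In logarithmic coordinates $f_L$ becomes $\int_{L\Pi}\tilde f_p(\varsigma,b-g)\,dg$. This function is bounded uniformly in $L$, and it differs from $\chi_{L\Pi}(g')\widetilde{(Sf)}_p(\varsigma,c)$ by at most $C\exp[-c_0(|c|+\operatorname{dist}(g',\partial(L\Pi)))]$. Hence
\begin{equation}\label{norm}
\|f_L\|_p^p=|\Pi|L^m[Sf]_p^p+O(L^{m-1}).
\end{equation}

Fix $0<A'<A$, where $A$ is the mass of $K$ in Theorem \ref{T1} and $A=A(D)\le\infty$ in Theorem \ref{T2}. We choose $f\in C_c^\infty$ and a smooth $\varphi$ with
\[
\varphi(0)=1,\qquad [Sf]_p\le(A')^{-1/\beta}.
\]
For Theorem \ref{T2}, take $\varphi\in C_c^\infty$ from \eqref{dual} and $f=D\varphi$. For Theorem \ref{T1}, take $\varphi=T_Kf$; a suitable $f$ exists by \eqref{unf}, since the functions $Sf$ are dense in $L^p$ of the quotient.

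Let $\Pi=\{g\in\g:g\le a,\ \tr g\ge0\}$ realize $v$ in \eqref{v}, and let
\[
u_L=\int_{L\Pi}\varphi\circ\delta_g\,dg .
\]
Then $Du_L=f_L$, respectively $u_L=T_Kf_L$.

By ii), none of the linear forms $g_1,\dots,g_n,\tr g$ vanishes on $\g$. A slab of unit width for any of them therefore meets $L\Pi$ in a set that is covered by $O(L^{m-1})$ unit balls. This has three consequences.
\begin{itemize}
\item On the box $B_L=\{|x_i|\le e^{-La_i}\}$, which has measure $2^ne^{-L}$,
\[
|u_L-vL^m|\le C\int_{L\Pi}\sum_ie^{g_i-La_i}dg\le CL^{m-1}.
\]
\item The box $B_L$ and the support of $f_L$ lie in an open set $\Omega_L$ of measure at most $C\sum_{j\ge0}L^{m-1}e^{-j}\le CL^{m-1}$. If $\varphi\in C_c^\infty$, we may take $\Omega_L$ to contain the support of $u_L$.
\item If $\varphi\in C_c^\infty$, Young's convolution inequality on each coset of $\g$, in logarithmic coordinates, gives $\|u_L\|_q^q\le C\int_{L\Pi}e^{-\tr g}dg\le CL^{m-1}$.
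\end{itemize}
By \eqref{norm}, $\|f_L\|_p\le N_L:=(A')^{-1/\beta}(vL^m)^{1/p}(1+C/L)$. The functions $w_L=u_L/N_L$ are thus admissible, and
\[
|w_L|^{\beta/m}\ge(A'v)^{1/m}L-C\quad\text{on }B_L .
\]
For Theorem \ref{T2} we also have $\|w_L\|_q^q\le CL^{m-1-mq/p}$.

If the exponential constant exceeds $(A'v)^{-1/m}$, the integrals over $B_L$ grow exponentially in $L$, while the right sides grow at most polynomially. Since $\|w_L\|_p^p\le C/L$, the same applies to \eqref{ruf} after dividing $w_L$ by $1+C/L$. Letting $A'\to A$ proves the claims about $\gamma$.

For \eqref{bdd}, use instead a set $\Pi=\{g\in\g:0\le g\le a\}$ that realizes $v_0$. Then all the $\Omega_L$ lie in one bounded set, which a fixed dilation and left translation move into $\Omega$. This completes (a).

For (b) take $A'=A$. At the critical constant, the integral of $|w_L|^{\theta\beta/m}\exp[\gamma|w_L|^{\beta/m}]$ over $B_L$ is at least $cL^\theta$. This forces $\theta\le m-1$ in \eqref{I1} and $\theta\le m-1-mq/p$ in \eqref{I2}. \qed

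\section{Inequalities with exact growth conditions for constant coefficient operators}

In this section the group law is addition. Let
\[
D=\sum_{\alpha\in\mathcal A}c_\alpha\partial^\alpha,\qquad P(\xi)=\sum_{\alpha\in\mathcal A}c_\alpha(i\xi)^\alpha,\qquad c_\alpha\in\R^N\setminus\{0\},
\]
where $\mathcal A$ is a finite set of multi-indices. Then $D$ is critical for
\[
\g=\{g\in\R^n:\ \alpha\cdot g=\tr g/p\ \text{ for all }\alpha\in\mathcal A\}.
\]
We assume that $\g$ contains a vector with positive entries.

\begin{theorem}\label{T4}
(a) If $p=2$, then $A(D)=(2\pi)^{-n}\big[\,|P|^{-1}\big]_2^2$, whether or not this is finite.

(b) Let $1<p<\infty$. Suppose that $(1/p,\dots,1/p)$ lies in the relative interior of the convex hull of $\mathcal A$, and that $|P(\xi)|\ge c\sum_{\alpha\in\mathcal A}|\xi^\alpha|$. Then $A(D)<\infty$ and $D$ is regular. Hence \eqref{I1}, \eqref{I2} and \eqref{ruf} hold with $m=n-\dim\operatorname{conv}\mathcal A$ and with the sharp constant $(A(D)v)^{-1/m}$.
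\end{theorem}

The lower bound on $|P|$ is automatic when $Du=(\partial^\alpha u)_{\alpha\in\mathcal A}$. The proof uses the following lemma, which is proved in Appendix C.

\begin{lemma}\label{L3}
Let $z:\R^n\to\R^d$ be measurable, and let $\Lambda\ge0$ be Lipschitz on $\R^d$. Suppose that $J_\delta=e^{\tr z/\beta-\delta\Lambda(z)}$ is Riesz-like for every $\delta>0$. Let functions $K_j,\psi_j$, for $j\in\Z^d$, satisfy
\begin{equation}\label{lp}
|K_j|\le Ce^{\tr z/\beta-\Lambda(j)-\sigma|j-z|},\qquad |\psi_j|\le Ce^{\tr j}\prod_{\nu=1}^d(1+e^{j_\nu-z_\nu})^{-2}
\end{equation}
for some $\sigma>0$. Suppose also that $\int K_j\cdot Du=\int\psi_ju$ and $\sum_j\int\psi_ju=u(0)$ for $u\in C_c^\infty$. Put $K^0=\sum_jK_j$. Then there are $H^0$ and $\rho$ with
\[
u(0)=\int K^0\cdot Du=\int H^0\cdot Du+\int\rho\,u ,
\]
where $\rho$ is $r$-localized for every $1<r<\infty$. Moreover, for small $\eta>0$, the functions $H^0$ and $K^0-H^0$ are dominated by $\g_0$-invariant functions with finite norms $\nz\cdot_{\beta-\eta}$ and $\nz\cdot_{\beta+\eta}$, respectively.
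\end{lemma}

\noindent{\bf Proof of Theorem \ref{T4}.}
(a) Apply \eqref{norm} to $f$ and to $\hat f$, and use Plancherel's theorem. This gives $[Sf]_2^2=(2\pi)^{-n}[S\hat f]_2^2$. For $f=D\varphi$ we have
\[
S\hat f=P\Phi,\qquad \Phi=\int_\g e^{\tr g}\hat\varphi\circ\delta_g\,dg,\qquad (2\pi)^n\varphi(0)=\sum_\varsigma\int_{\R^n/\g}\tilde\Phi_1 .
\]
By \eqref{dual} and the Cauchy--Schwarz inequality, $A(D)\le(2\pi)^{-n}[\,|P|^{-1}]_2^2$. By density we may allow Schwartz functions $\varphi$ in \eqref{dual}. Then $\Phi$ can be $|P|^{-2}$ times any even, smooth, compactly supported cutoff on the quotient of $\{P\ne0\}$. This gives equality.

(b) Take $d=n$, $z=b$, and $\Lambda(b)=\max_{\alpha\in\mathcal A}\alpha\cdot b-\tr b/p$. The function $\Lambda$ is $\g$-invariant. The condition on the relative interior gives $\Lambda(b)\ge c\operatorname{dist}(b,\g)$, so each $J_\delta$ is Riesz-like. Choose $\zeta\in C_c^\infty(\R)$ with $\sum_{l\in\Z}\zeta(\cdot-l)=1$, and let
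\[
\hat\psi_j(\xi)=\prod_\nu\zeta(\log|\xi_\nu|-j_\nu),\qquad\hat K_j=\hat\psi_j\,P/|P|^2 .
\]
On the support of $\hat\psi_j$, $|P|$ is comparable to $e^{\tr j/p+\Lambda(j)}$. Also $|\xi^\mu\partial^\mu P|\le C_\mu|P|$ for all $\mu$. Integration by parts gives
\[
|K_j|\le Ce^{\tr j/\beta-\Lambda(j)}\prod_\nu(1+e^{j_\nu-b_\nu})^{-2},
\]
so the hypotheses of Lemma \ref{L3} hold. We have $|K^0|\le CJ_\delta$ for small $\delta$. The Fourier transform of $K^0$ is $P/|P|^2$, a function bounded by $C\prod_\nu|\xi_\nu|^{-1/p}$, so $K^0$ is $\beta$-homogeneous. Thus $K^0$ is a fundamental kernel, and $A(D)<\infty$.

The minimal kernel $K$ may differ from $K^0$, and we have no pointwise estimates for it. We use a splitting by size, in the spirit of [RW], together with a transference argument (compare [CW]).

Let $Q$ be the self-adjoint Fourier multiplier with symbol $PP^*/|P|^2$. It commutes with the dilations, and $QD=D$. By the weighted Marcinkiewicz theorem [Ku], a multiplier $M$ with $|\xi^\mu\partial^\mu M|\le C$ for $\mu\in\{0,1\}^n$ is bounded on $L^r(w)$, $1<r<\infty$, whenever $w$ is a product of one-dimensional $A_r$ weights. So $Q$ is bounded on $L^r(w_\varepsilon)$ for small $\varepsilon\ge0$, where $w_\varepsilon=\exp(-\varepsilon\sum_\nu|b_\nu|)$. By interpolation with change of measure, the bound is uniform as $\varepsilon\to0$. For $\g_0$-invariant $W$, integration over the cosets of $\g_0$ and Fatou's lemma give
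\[
\varepsilon^{m-1}\int|W|^rw_\varepsilon\le C\nz W_r^r,\qquad \nz W_r^r\le C\liminf_{\varepsilon\to0}\varepsilon^{m-1}\int|W|^rw_\varepsilon .
\]
Hence
\begin{equation}\label{tra}
\nz{QW}_r\le C_r\nz W_r,\qquad 1<r<\infty .
\end{equation}

We claim that $QK_>+QK_<=K^0$. Let $\hat f\in C_c^\infty((\R\setminus\{0\})^n)$. Then $Qf=D\varphi$ with $\hat\varphi=P^*\hat f/|P|^2$, and so
\[
\int(QK_>+QK_<)\cdot f=\int K\cdot D\varphi=\varphi(0)=\int K^0\cdot f .
\]
By \eqref{split}, both sides of the claim lie in $L^{\beta-\eta}(w_\varepsilon)+L^{\beta+\eta}(w_\varepsilon)$. For small $\varepsilon$ such $f$ are dense in the intersection of the two dual spaces, as one sees by removing the low and high frequencies of a Schwartz function in each variable. The claim follows.

Now put
\[
E=H^0-QK_>=(H^0-K^0)+QK_< .
\]
By Lemma \ref{L3}, \eqref{split} and \eqref{tra}, the first expression controls $E$ at the exponent $\beta-\eta$ and the second at $\beta+\eta$. So $E$ is $\beta$-localized. Since $QD=D$, we have $\int(K_>-QK_>)\cdot Du=0$. Hence $\int(K_>+E)\cdot Du=\int H^0\cdot Du$, which gives \eqref{reg}. \qed

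\begin{rk}\label{zyg}
Let $Du=(u_{xy},u_z)$ on $\R^3$ and $p=2$. Then $\g=\{(s,r,s+r)\}$ gives the Zygmund dilations. With $dg=ds\,dr$,
\[
A(D)=\frac4{(2\pi)^3}\int_\R\frac{d\xi}{1+\xi^2}=\frac1{2\pi^2},\qquad
v=\max_{a_3\ge0}\int_0^{a_3}(1-a_3-\tau)_+\,d\tau=\frac16 .
\]
So the best constant in \eqref{I3} is $2\sqrt3\,\pi$. The maximum occurs at $a_3=1/3$, $a_1+a_2=2/3$. Thus the boxes $B_L$ of Section 6 are not Zygmund dilates of a cube.
\end{rk}

\section{Moser--Trudinger inequalities on product spaces}

For $\nu=1,\dots,m$, let $D_\nu$ be a critical operator on a group with one dilation parameter, all with the same $p$. Normalize $dg=d(\tr g)$ on each factor. By Theorems \ref{T2} and \ref{T3}, the classical sharp constant of $D_\nu$ is then $\gamma_\nu=1/A(D_\nu)$. We assume that $D_\nu$ has a minimal kernel $K^{(\nu)}$ that is smooth away from $0$.

This assumption holds for Adams' operators $\nabla^\alpha$, as shown in the proof below. On a Heisenberg group it holds for the horizontal gradient, since the smooth kernel of [CL] yields the sharp constant. It also holds for integer powers of the sub-Laplacian of order less than the homogeneous dimension, whose homogeneous fundamental solutions are unique and smooth away from $0$ by hypoellipticity.

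\begin{theorem}\label{T5}
The operator $D=D_1\otimes\dots\otimes D_m$ satisfies \eqref{I1}, \eqref{I2} and \eqref{ruf} with the sharp constant
\[
\gamma=(m!\,\gamma_1\cdots\gamma_m)^{1/m}.
\]
On a nonempty bounded open set, \eqref{bdd} holds if and only if $\gamma'\le m(\gamma_1\cdots\gamma_m)^{1/m}$. If each $D_\nu$ is one of Adams' operators, the powers in front of the exponential in \eqref{I1} and \eqref{I2} are also sharp.
\end{theorem}

\noindent{\bf Proof.}
Here $v=1/m!$ and $v_0=m^{-m}$. The kernel $K=\bigotimes K^{(\nu)}$ is fundamental. Tensor products of test functions in \eqref{dual} show that it is minimal, so $A(D)=\prod_\nu\gamma_\nu^{-1}$.

On the $\nu$-th factor fix a homogeneous norm, and let $e^{-z_\nu}$ be the volume of the centered ball whose boundary passes through the $\nu$-th variable. Fix $\phi\in C_c^\infty$ with integral $1$, and for $l\in\Z$ let
\[
\phi_l=e^l\phi\circ\delta_{lg_*},\qquad \psi_l^{(\nu)}=\phi_l-\phi_{l-1},\qquad K_l^{(\nu)}(y)=\int\psi_l^{(\nu)}(x)K^{(\nu)}(x^{-1}y)\,dx .
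\]
The function $K_0^{(\nu)}$ is bounded. Since $\psi_0^{(\nu)}$ has integral zero and $K^{(\nu)}$ is smooth away from $0$, it is $O(e^{(1/\beta+\sigma)z_\nu})$ at infinity for some small $\sigma>0$. By scaling,
\[
|K_l^{(\nu)}|\le Ce^{z_\nu/\beta-\sigma|l-z_\nu|}.
\]
The tensor products of these functions satisfy the hypotheses of Lemma \ref{L3}, whose proof does not use the group law, with $d=m$, $\Lambda=0$ and $K^0=K$. So $E=H^0-K_>=(H^0-K)+K_<$ is $\beta$-localized, and $D$ is regular.

For \eqref{bdd} only the endpoint remains. Normalize $Av_0=1$ and place $\Omega$ in a cube of side $1$. Apply Proposition \ref{P} with $U_\ell=U$ as in Section 3, $\theta=0$, and $\kappa=\chi_{(0,1]^n}M_ak$. Each coset of $\g$ meets $\{0\le b\le a'\}$ in a product of $m$ intervals of total length at most $(\tr a')_+$. Hence
\[
\int_{R_{a'}}\kappa^\beta\le A\,m^{-m}(\tr a')_+^m=(\tr a')_+^m .
\]
The other hypotheses are checked as in Section 3, with $h=0$.

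Finally, let $D_\nu=\nabla^\alpha$ and let $\varphi$ be radial with $\varphi(0)=1$. Then $SD_\nu\varphi$ is $p$-homogeneous and equivariant under the orthogonal group. It is therefore a multiple of $|K^{(\nu)}|^{\beta-2}K^{(\nu)}$, where $K^{(\nu)}$ is Adams' kernel. So H\"older's inequality in \eqref{unf} is an equality. This shows that Adams' kernel is minimal and that the infimum in \eqref{dual} is attained, also for the tensor product. Theorem \ref{T3}(b) applies. \qed

\medskip
The case $m=1$ of the next result is the theorem of Chang and Marshall [CM].

\begin{theorem}
Let $f=\sum_{j_1,\dots,j_m\ge1}c_jz^j$ satisfy $\sum j_1\cdots j_m|c_j|^2\le1$. Then
\[
\int_{\mathbb T^m}\exp\big[m|f|^{2/m}\big]\le C_m ,
\]
and the coefficient $m$ cannot be increased.
\end{theorem}

\noindent{\bf Proof.}
Use normalized measure on $\mathbb T$. The kernel $G(\tau)=\sum_{j\ge1}j^{-1/2}e^{ij\tau}$ satisfies $|G(\tau)|\le(\pi/|\tau|)^{1/2}+C$ for $|\tau|\le\pi$. We have $f=G^{\otimes m}*\varphi$ with $\|\varphi\|_2\le1$. The proof of Lemma \ref{L1}(a) applies on $\mathbb T^m$ and gives
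\[
f\prec\int M_ak\;\varphi^\sharp\,dt,\qquad k=\prod_\nu(t_\nu^{-1/2}+C)\chi_{(0,1]}(t_\nu).
\]
The function $k$ is dominated by the model kernel $C\prod_\nu t_\nu^{-1/2}$ for $\g=\R^m$. This gives (G1) and the bound on $R_a^c$. Also $\int_{R_{a'}}k^2$ vanishes unless $a'\ge0$, in which case it is at most $\prod_\nu(a'_\nu+C)\le(\tr a'/m+C)^m$. So Proposition \ref{P} applies to $m^{m/2}f$ with $\theta=0$.

For sharpness, let $f_N=(\sum_{j\le N}1/j)^{-1/2}\sum_{j\le N}z^j/j$ and $f=\prod_\nu f_N(z_\nu)$. Then $|f|^{2/m}\ge\log N-C$ on a set of measure $cN^{-m}$. \qed

\section{The operator $XY$ on the Heisenberg group}

Write $\mathbb H^1=\R^3$ with $(x,y,t)(x',y',t')=(x+x',y+y',t+t'+xy')$. The horizontal fields are $X=\partial_x$ and $Y=\partial_y+x\partial_t$.

\begin{theorem}
For every open $\Omega\subset\mathbb H^1$ of finite measure and every $u\in C_c^\infty(\Omega)$ with $\|XYu\|_2\le1$,
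\[
\int_\Omega(1+|u|)\,e^{\sqrt6\,\pi|u|}\,dx\,dy\,dt\le C|\Omega| .
\]
The constant $\sqrt6\,\pi$ is sharp.
\end{theorem}

\noindent{\bf Proof.}
The Zygmund dilations of Remark \ref{zyg} are automorphisms, and $XY$ is critical for them with $p=2$. Since $v=1/6$, it is enough to show that $A(XY)=\pi^{-2}$.

Let $K$ be Riesz-like. On each of the four quadrants of the $(x,y)$-plane, its Fourier transform in $t$ has the form $\hat K=w(\lambda xy)$ with $w\in L^2(\R)$. Its mass is $(2\pi)^{-1}\sum\|w\|_2^2$, the sum being over the quadrants. The kernel is fundamental if and only if $YXK=\delta_0$, that is,
\begin{equation}\label{H}
\partial_y\big(e^{i\lambda xy}\partial_x\hat K\big)=\delta(x)\delta(y)\qquad\text{for all }\lambda\ne0 .
\end{equation}

Fix $\lambda\ne0$ and let $z=\lambda xy$. On each half-plane $\pm x>0$, equation \eqref{H} implies that $e^{iz}zw'(z)$ is constant. Since $w\in L^2$, we get $\hat K=c(x)\mathcal I(z)$, where $c(x)=c_\pm$ for $\pm x>0$ and
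\[
\mathcal I(z)=\int_1^\infty e^{-irz}\frac{dr}r=-\log|z|-c_0-\frac{i\pi}2\operatorname{sgn}z+\int_0^z\frac{1-e^{-i\tau}}\tau\,d\tau .
\]
Here $c_0$ is Euler's constant. The distribution $\Gamma=\partial_x\big(c(x)\log|x|\big)$ satisfies $x\Gamma=c(x)$, so $e^{iz}\Gamma=\Gamma+c(x)(e^{iz}-1)/x$. Therefore
\[
e^{iz}\partial_x\hat K=-\Gamma-\delta(x)\Big[(c_+-c_-)(\log|\lambda y|+c_0)+\frac{i\pi}2(c_++c_-)\operatorname{sgn}(\lambda y)\Big].
\]
Thus \eqref{H} holds exactly when $c_+=c_-=i\operatorname{sgn}\lambda/(2\pi)$. The resulting $K$ is real and homogeneous, and it is the only fundamental kernel. Since $\|\mathcal I\|_2^2=2\pi$, its mass is $4(2\pi)^{-2}=\pi^{-2}$. \qed

\appendix
\bigskip
\noindent{\LARGE\bf Appendices}

\section{Proof of Lemma \ref{L1}}

(a) In one variable, for nonnegative $\phi,k,f$ and any constant $c$, O'Neil's inequality reads
\begin{equation}\label{on}
\iint\phi(x)k(y-x+c)f(y)\,dx\,dy\le\int_0^\infty\phi^*(s)\Big(\int_s^\infty k^*f^*+\frac1s\int_0^sk^*\int_0^sf^*\Big)ds .
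\end{equation}
By the layer cake formula it suffices to check this for indicators of sets of finite measures $e_1,e_2,e_3$. The left side is then at most $\min\{e_1e_2,e_1e_3,e_2e_3\}$. The bracket equals $\min\{e_2,e_3,e_2e_3/s\}$, and its integral over $(0,e_1)$ is at least that number.

The right side of \eqref{on} is the integral of $\phi^*(s)k^*(r)f^*(t)$ against a fixed positive measure on $(0,\infty)^3$. Consider $\iint\phi(x)|K(x^{-1}y)||f(y)|\,dx\,dy$. The variables $x_n,y_n$ enter $x^{-1}y$ only through its last coordinate, which has the form $y_n-x_n+c$ with $c$ depending on the other variables. Apply \eqref{on} in these two variables. Then fix $(s_n,r_n,t_n)$ and repeat in $x_{n-1},y_{n-1}$, and so on. The result is
\[
\int\phi\;T_{|K|}|f|\,dx\le\int\phi^\sharp(s)\Big(\int M_aK^\sharp\;f^\sharp\,dt\Big)ds,\qquad s_i=e^{-a_i}.
\]
Let $\phi=\chi_\Sigma$ with $|\Sigma|<\infty$. Then $\phi^\sharp$ is the indicator of a set $\Sigma^\sharp$ of the same measure, so
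\[
\int_\Sigma(|u|-\lambda)\,dx\le\int_{\Sigma^\sharp}(U-\lambda)_+\,ds .
\]
Taking the supremum over $\Sigma$ gives \eqref{prec}. If $\Sigma$ lies in a cube of side $1$, then $\Sigma^\sharp\subset(0,1]^n$, which gives the last assertion.

(b) Rearrangement in $x_i$ preserves homogeneity, and we show that it preserves the mass. If the $i$-th coordinate vector is not in $\g$, choose a linear projection $\varpi$ onto $\g$ that annihilates it, and a function $\zeta\ge0$ on $\g$ with integral $1$. The mass equals $\int|K|^\beta\zeta(\varpi b)\,dx$, and the weight does not depend on $x_i$. If the $i$-th coordinate vector is in $\g$, then $|K|=c_\pm|x_i|^{-1/\beta}$ for $\pm x_i>0$, with $c_\pm$ depending on the other variables. The rearrangement is $(c_+^\beta+c_-^\beta)^{1/\beta}t_i^{-1/\beta}$, which has the same mass.

(c) We may assume that $W$ is $\g_0$-invariant. No coordinate vector lies in $\g_0$, so the argument in (b) gives $\nz{W^\sharp}_s=\nz W_s$. For $s=r\pm\eta$ define
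\[
k_s^\beta=\int_\R e^\tau\big(W^\sharp\circ\delta_{\tau g_*}\big)^s\,d\tau .
\]
Then $k_s$ is a model kernel, with mass a constant multiple of $\nz W_s^s$. Since $W^\sharp$ is nonincreasing and $g_*$ is positive, the part $\tau\le0$ of the integral is at least $(W^\sharp)^s$. The claim follows with $k_0=k_{r-\eta}+k_{r+\eta}$ and $\epsilon=\eta/(r+\eta)$. The last assertion holds because $k^\beta\Theta_0(k)=\min\{k^{\beta(1+\epsilon)},k^{\beta(1-\epsilon)}\}$. \qed

\section{Proof of Lemma \ref{L2}}

Let $\Delta(a,h)=\{b\le a,\ \tr b\ge h\}$. Each coset of $\g$ has a representative of trace $h$, so by \eqref{v} it meets $\Delta(a,h)$ in volume at most $v(\tr a-h)_+^m$. By \eqref{om}, $k^\beta>e^h$ implies $\tr b\ge h-C$. Integrating $\omega$ over the cosets gives \eqref{e1}.

The simplex $\Delta(a,h)$ has diameter at most $C(\tr a-h)_+$. By ii), the forms $b_1,\dots,b_n,\tr b$ are nonzero on $\g$. Hence:
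\begin{quote}
$(*)$ On any coset of $\g$, the part of $\Delta(a,h)$ where one of these forms lies in a given unit interval has volume at most $C\big(1+(\tr a-h)_+\big)^{m-1}$.
\end{quote}

For \eqref{e2}, split $R_a$ into the sets where $j-1\le|\log k^\beta-h|<j$, with $j\ge1$. The $j$-th set lies in $\Delta(a,h-j-C)$. On each coset $\omega$ is constant, so $\tr b$ is confined to two unit intervals. By $(*)$ the integral is at most
\[
C\sum_je^{-\epsilon j}(L+j)^{m-1}\le CL^{m-1}.
\]

For \eqref{e3} we may decrease $\epsilon$ so that $\epsilon<r-1$. H\"older's inequality gives
\[
s\Big(\frac1s\int_0^sH\Big)^r\le C\int_0^sH(t)^r(t/s)^\epsilon dt .
\]
Split $R_a^c$ according to the set of indices $i$ with $b_i\ge a_i$, and use this estimate in those variables. Together with \eqref{om} we obtain
\[
\int_{R_a^c}(M_aH)^rdt\le C\int_{R_a^c}\omega(b)e^{-\epsilon\mu(b)}db,\qquad\mu(b)=\max\big\{h-\tr b,\ \max_i(b_i-a_i)\big\}\ge0 .
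\]
The set where $j-1\le\mu<j$ lies in $\Delta\big(a+(j,\dots,j),h-j\big)$ and in the union of the $n$ slabs $0\le b_i-a_i<j$. By $(*)$ the integral is at most $C\sum_je^{-\epsilon j}j(L+j)^{m-1}\le CL^{m-1}$.

For \eqref{e4}, since $\frac1r+\sigma<1$, we have
\[
M_a\big(e^{(\frac1r+\sigma)\tr b}\big)\le Ce^{(\frac1r+\sigma)\tr(a\wedge b)} .
\]
Also $F\,dt=\tilde F_{r'}\,e^{-\tr b/r}db$. So we may take $\Phi=C\,\vartheta^{\otimes n}*\tilde F_{r'}$, where $\vartheta(\tau)=\min\{e^{-\sigma\tau},e^{\tau/r}\}$. Since $\vartheta\in L^1\cap L^\infty$, Young's inequality gives the bound on $\|\Phi\|_s$. \qed

\section{Proof of Lemma \ref{L3}}

Since $\Lambda$ is nonnegative and Lipschitz, for any $c_1,c_2>0$ there is $c_3>0$ such that, for small $|\tau|$,
\begin{equation}\label{sum}
\sum_{j\in\Z^d}e^{\tau\tr j-c_1\Lambda(j)-c_2|j-z|}\le Ce^{\tau\tr z-c_3\Lambda(z)} .
\end{equation}
Let $I=\{j:\tr j+\Lambda(j)\le0\}$, and put
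\[
H^0=\sum_{j\notin I}K_j,\qquad\rho=\sum_{j\in I}\psi_j .
\]
By \eqref{lp} and \eqref{sum}, $\sum_j|K_j|\le CJ_\delta$ for small $\delta$. Fix a small $\tau>0$. Outside $I$ we have $1\le e^{\tau(\tr j+\Lambda(j))}$, and on $I$ we have $1\le e^{-\tau\tr j}$. Inserting these factors and using \eqref{sum}, we find for small $\delta$
\[
|H^0|\le C\min\{J_\delta,J_\delta^{1+\tau\beta}\},\qquad|K^0-H^0|\le C\min\{J_\delta,J_\delta^{1-\tau\beta}\}.
\]
The assertions about $H^0$ and $K^0-H^0$ follow from \eqref{split}.

For $j\in I$ and $1<s<\infty$, \eqref{lp} gives
\[
|\psi_j|\le Ce^{\tr j/s'+\tr z/s-|j-z|/s}\le Ce^{\tr z/s-\Lambda(j)/s'-|j-z|/s}.
\]
So $|\rho|\le CJ_\delta^{\beta/s}$ when $\delta$ is small in terms of $s$. Take two values $s_1<r<s_2$ and use \eqref{split} again. This shows that $\rho$ is $r$-localized.

All these majorants are locally integrable, by \eqref{unf} and because $J_\delta^{\beta/s}$ is $s$-homogeneous with $[J_\delta^{\beta/s}]_s<\infty$. We may therefore sum the identities $\int K_j\cdot Du=\int\psi_ju$ term by term, which gives the two formulas for $u(0)$. \qed

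\begin{thebibliography}{BMT}
\bibitem[A]{A} Adams D.R., \emph{A sharp inequality of J. Moser for higher order derivatives}, Ann. of Math. {\bf128} (1988), 385--398.
\bibitem[B]{B} Blozinski A.P., \emph{Multivariate rearrangements and Banach function spaces with mixed norms}, Trans. Amer. Math. Soc. {\bf263} (1981), 149--167.
\bibitem[BMT]{BMT} Balogh Z.M., Manfredi J.J., Tyson J.T., \emph{Fundamental solution for the $Q$-Laplacian and sharp Moser--Trudinger inequality in Carnot groups}, J. Funct. Anal. {\bf204} (2003), 35--49.
\bibitem[CL]{CL} Cohn W.S., Lu G., \emph{Best constants for Moser--Trudinger inequalities on the Heisenberg group}, Indiana Univ. Math. J. {\bf50} (2001), 1567--1591.
\bibitem[CM]{CM} Chang S.-Y.A., Marshall D.E., \emph{On a sharp inequality concerning the Dirichlet integral}, Amer. J. Math. {\bf107} (1985), 1015--1033.
\bibitem[CW]{CW} Coifman R.R., Weiss G., \emph{Transference methods in analysis}, CBMS Regional Conference Series {\bf31}, Amer. Math. Soc., 1977.
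\bibitem[FM1]{FM1} Fontana L., Morpurgo C., \emph{Adams inequalities on measure spaces}, Adv. Math. {\bf226} (2011), 5066--5119.
\bibitem[FM2]{FM2} Fontana L., Morpurgo C., \emph{Sharp exponential integrability for critical Riesz potentials and fractional Laplacians on $\R^n$}, Nonlinear Anal. {\bf167} (2018), 85--122.
\bibitem[FP]{FP} Fefferman R., Pipher J., \emph{Multiparameter operators and sharp weighted inequalities}, Amer. J. Math. {\bf119} (1997), 337--369.
\bibitem[IMN]{IMN} Ibrahim S., Masmoudi N., Nakanishi K., \emph{Trudinger--Moser inequality on the whole plane with the exact growth condition}, J. Eur. Math. Soc. {\bf17} (2015), 819--835.
\bibitem[KS]{KS} Krbec M., Schmeisser H.-J., \emph{Critical imbeddings with multivariate rearrangements}, Studia Math. {\bf181} (2007), 255--284.
\bibitem[Ku]{Ku} Kurtz D.S., \emph{Littlewood--Paley and multiplier theorems on weighted $L^p$ spaces}, Trans. Amer. Math. Soc. {\bf259} (1980), 235--254.
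\bibitem[LTZ]{LTZ} Lu G., Tang H., Zhu M., \emph{Best constants for Adams' inequalities with the exact growth condition in $\R^n$}, Adv. Nonlinear Stud. {\bf15} (2015), 763--788.
\bibitem[Mo]{Mo} Moser J., \emph{A sharp form of an inequality by N. Trudinger}, Indiana Univ. Math. J. {\bf20} (1970/71), 1077--1092.
\bibitem[MQ]{MQ} Morpurgo C., Qin L., \emph{Sharp Adams inequalities with exact growth conditions on metric measure spaces and applications}, arXiv version of November 2022.
\bibitem[MS]{MS} Masmoudi N., Sani F., \emph{Higher order Adams' inequality with the exact growth condition}, Commun. Contemp. Math. {\bf20} (2018), 1750072.
\bibitem[ON]{ON} O'Neil R., \emph{Convolution operators and $L(p,q)$ spaces}, Duke Math. J. {\bf30} (1963), 129--142.
\bibitem[Q]{Q} Qin L., \emph{Adams inequalities with exact growth condition for Riesz-like potentials on $\R^n$}, Adv. Math. {\bf397} (2022), 108195.
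\bibitem[RS]{RS} Ricci F., Stein E.M., \emph{Multiparameter singular integrals and maximal functions}, Ann. Inst. Fourier {\bf42} (1992), 637--670.
\bibitem[Ruf]{Ruf} Ruf B., \emph{A sharp Trudinger--Moser type inequality for unbounded domains in $\R^2$}, J. Funct. Anal. {\bf219} (2005), 340--367.
\bibitem[RW]{RW} Rochberg R., Weiss G., \emph{Derivatives of analytic families of Banach spaces}, Ann. of Math. {\bf118} (1983), 315--347.
\bibitem[W]{W} Wang Z., \emph{Fractional integrals associated with Zygmund dilations}, arXiv:2504.09092.
\end{thebibliography}

\end{document}
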